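\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\FH}{\mathsf{FH}}
\newcommand{\PS}{\mathsf{PS}}
\newcommand{\DN}{\textup{(DN)}}
\newcommand{\Om}{\textup{($\Omega$)}}
\newcommand{\Db}{\mathbf{D}^b}
\newcommand{\Kb}{\mathbf{K}^b}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Power series spaces and the heart of the Fr\'echet--Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46A45, 46A63, 46M18, 46A13, 18G80}

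\begin{abstract}
The homological algebra of Fr\'echet--Hilbert spaces, and of their dual LB-spaces, is governed by the invariants \DN{} and \Om. Power series spaces of infinite type have both. Whether they are the only such spaces is the general form of Mityagin's problem on complemented subspaces. Earlier affirmative answers need a further hypothesis, such as tameness, stability or nuclearity.

We show that no further hypothesis is needed: a Fr\'echet--Hilbert space has \DN{} and \Om{} if and only if it is the space of smooth vectors of a self-adjoint operator. Consequently, every complemented subspace of a power series space of infinite type, or of its dual, is isomorphic to a coordinate subspace. This identifies the objects of the natural tilting subcategory in the left heart of the Fr\'echet--Hilbert spaces.

The proof rests on a perturbation theorem which makes two almost interlaced flags in a Hilbert space exactly interlaced.
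\end{abstract}

\maketitle

\section{Introduction}

Many categories of functional analysis lie inside an abelian category with the same derived category. For a quasi-abelian category, this is the left heart of Schneiders \cite{Sch99}. Henrard, Kvamme, van Roosmalen and Wegner \cite{HKRW23} extended the construction to additive regular categories, and thereby to LB-spaces; further examples are treated in \cite{LW26}. These results make Ext groups and resolutions available. They do not say which spaces the resolutions should be built from.

For Fr\'echet--Hilbert spaces, and dually for LB-spaces with Hilbert steps, there is a classical candidate. Given a set $I$ and a map $\alpha\colon I\to[0,\infty)$, the \emph{power series space of infinite type} is
\[
\Lambda_\infty(\alpha)=\Bigl\{\xi=(\xi_i)_{i\in I}\;\Big|\;\sum_{i\in I}|\xi_i|^2e^{2k\alpha_i}<\infty\text{ for all }k\in\mathbb N\Bigr\}.
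\]
We impose no growth condition on $\alpha$. Up to isomorphism, these are the spaces of smooth vectors of self-adjoint operators. Examples are the space $s$ of rapidly decreasing sequences, the entire functions, and the Sobolev space $\bigcap_kH^k(\mathbb R^d)$. They all have the invariants \DN{} and \Om{} of Vogt and Wagner \cite{Vog77,VW80}, which force short exact sequences to split. The invariants pass to complemented subspaces, but it is not clear that the coordinates do. This raises two questions, of which the second contains the first.

\begin{question}\label{q:intro}
\begin{enumerate}
\item Is every complemented subspace of a power series space of infinite type isomorphic to such a space?
\item Is every Fr\'echet--Hilbert space with \DN{} and \Om{} isomorphic to such a space?
\end{enumerate}
\end{question}

The first question is due to Mityagin. Its analogue for power series spaces of finite type was settled by Mityagin and Henkin \cite{Mit71,MH71}, and Vogt \cite{Vog82} characterized those spaces by invariants. In infinite type, Dubinsky and Vogt \cite{DV89} treated tame power series spaces. Aytuna, Krone and Terzio\u{g}lu \cite{AKT89} treated nuclear spaces with a stable associated exponent sequence. Vogt \cite{Vog03} carried the structure theory, and sufficient conditions of this kind, beyond the nuclear case.

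The closest earlier result is that of Dronov and Kaplitskii \cite{DK18}: complemented subspaces of regular nuclear K\"othe spaces of class $(d_1)$ have bases. This includes $s$, and so answers Question \ref{q:intro} for nuclear spaces. Their method passes to the matrix of absolute values of a projection, which is continuous because of nuclearity. To our knowledge, the question has remained open without nuclearity, even for Schwartz spaces. We answer it in full.

\begin{theorem}\label{thm:A}
The following are equivalent for a Fr\'echet--Hilbert space $E$:
\begin{enumerate}
\item $E$ has \DN{} and \Om,
\item $E$ is isomorphic to a power series space of infinite type,
\item $E$ is isomorphic to a complemented subspace of such a space.
\end{enumerate}
In this case, the completion of $E$ for any dominating Hilbert norm carries a self-adjoint operator $A\geq1$ with $E=\bigcap_kD(A^k)$.
\end{theorem}

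The space $E$ need not be nuclear, Montel or separable. The proof is independent of \cite{DK18}, so it also gives a new solution of Mityagin's problem for $s$. It does not cover the K\"othe spaces in \cite{DK18} that are not power series spaces. Theorem \ref{thm:A} follows from Theorem \ref{thm:main} in the text, and it leads to the following classification.

\begin{theorem}\label{thm:B}
Let $\alpha\colon I\to[0,\infty)$. Every complemented subspace of $\Lambda_\infty(\alpha)$ is isomorphic to $\Lambda_\infty(\alpha|_{J})$ for some $J\subseteq I$. Every complemented subspace of the LB-space $\Lambda_\infty(\alpha)'$ is isomorphic to $\Lambda_\infty(\alpha|_J)'$ for some $J\subseteq I$.
\end{theorem}

In Section \ref{sec:heart} we return to the left heart of the separable Fr\'echet--Hilbert spaces. By Vogt's splitting theory, its bounded derived category is generated by the space $\Lambda$ of entire $\ell_2$-valued functions, which has no self-extensions. Theorem \ref{thm:A} shows that the spaces $E$ with $\Ext^1(E,\Lambda)=\Ext^1(\Lambda,E)=0$ are exactly the power series spaces.

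Our proof of Theorem \ref{thm:A} starts from the idea of \cite{Mit71,MH71} that two Hilbert norms determine a self-adjoint operator. In finite type, one pair of norms suffices. We use an infinite sequence of pairs, each of which extrapolates to a power series space $S_n$. The invariants say that the spectral flags of consecutive pairs are almost interlaced. In Section \ref{sec:flags} we make them exactly interlaced. In Section \ref{sec:scales} we deduce isomorphisms $S_n\to S_{n+1}$ close to the identity, and in Section \ref{sec:main} we compose them.

Such an infinite composition may fail to be an isomorphism, as in the Fatou--Bieberbach phenomenon \cite{DE86}. This is prevented by the key feature of Proposition \ref{prop:flags}: one of the two inclusions between the flags is made exact without any shift of the index.

\section{Preliminaries}

This section fixes notation and records some standard facts. Scalars are real or complex. We use the same letter for a closed subspace of a Hilbert space and for the orthogonal projection onto it. The letter $C$ denotes a constant which may change from line to line.

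\subsection{Scales}
A \emph{scale} is a Hilbert space $H$ with a possibly unbounded self-adjoint operator $a\geq0$. We write $P^a_s$ for the spectral projection of $a$ for $[0,s]$, and $\|x\|_{a,r}=\|e^{ra}x\|$. The Hilbert space $H_a^r$ is the domain of $e^{ra}$ if $r\geq0$, and the completion of $H$ for $\|\cdot\|_{a,r}$ if $r<0$. We put $H_a^\infty=\bigcap_rH^r_a$. Rounding $a$ up to an integer-valued operator shows that $H_a^\infty$ is isomorphic to a power series space of infinite type.

For $x\in H$ and $r\geq0$, the spectral theorem gives
\begin{equation}\label{eq:basic}
\|x\|^2\leq\|x\|_{a,-r}\|x\|_{a,r},\qquad
\|x\|_{a,-r}=\sup\{|\langle x,y\rangle| : \|y\|_{a,r}\leq1\}.
\end{equation}
Moreover, $x\in H_a^\infty$ if and only if $\dist(x,P^a_n)=O(e^{-kn})$ for every $k$. If $F\subseteq H$ is a densely embedded Hilbert space with $\|\cdot\|_H\leq\|\cdot\|_F$, there is a self-adjoint $b\geq0$ on $H$ with $H^1_b=F$ isometrically.

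\begin{lemma}\label{lem:shift}
Let $a,b\geq0$ be self-adjoint on $H$, let $T$ be bounded on $H$, and let $c>0$. Assume that $T$ maps $P^a_s$ into $P^b_{cs}$ for all large $s$. Then $T$ maps $H^{r'}_a$ boundedly into $H^r_b$ whenever $r\geq0$ and $r'>cr$.
\end{lemma}

\begin{proof}
For a large $n_0$, write $x=P^a_{n_0}x+\sum_{n>n_0}x_n$ with $x_n=(P^a_n-P^a_{n-1})x$. Then $\|Tx_n\|_{b,r}\leq\|T\|e^{crn-r'(n-1)}\|x\|_{a,r'}$, which is summable. The first term is at most $\|T\|e^{crn_0}\|x\|$.
\end{proof}

\subsection{The invariants}
A \emph{Fr\'echet--Hilbert space} is a Fr\'echet space whose topology is given by Hilbertian seminorms. We write $U_p$ for the closed unit ball of a seminorm $p$. The following are among the equivalent forms of the invariants in \cite[\S29]{MV97}. All seminorms in the definition are continuous.

\begin{definition}
Let $E$ be a Fr\'echet space.
\begin{enumerate}
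\item $E$ has \DN{} if it has a continuous norm $\|\cdot\|$, called \emph{dominating}, such that for every seminorm $p$ and every $\theta\in(0,1)$ there is a seminorm $q$ with $p\leq\|\cdot\|^{1-\theta}q^\theta$.
\item $E$ has \Om{} if for every seminorm $p$ there is a seminorm $q$ such that, for every seminorm $p'$, there is $M\geq1$ with
\[U_q\subseteq e^{-s}U_p+Me^{Ms}U_{p'}\qquad\text{for all }s\geq0.\]
\end{enumerate}
\end{definition}

A continuous norm which is larger than a dominating norm is dominating. Property \DN{} passes to closed subspaces and \Om{} to quotients. The space $H_a^\infty$ has \DN{} by H\"older's inequality, and \Om{} by the decomposition $x=(1-P^a_s)x+P^a_sx$. Thus $(2)\Rightarrow(3)\Rightarrow(1)$ in Theorem \ref{thm:A}.

\subsection{Triangular factorization}
A \emph{flag} $\Pi=(\Pi_j)_{j\geq j_0}$ is an increasing sequence of closed subspaces of $H$ with dense union. Its \emph{blocks} are $D_{j_0}=\Pi_{j_0}$ and $D_j=\Pi_j-\Pi_{j-1}$ for $j>j_0$. The \emph{entries} of a bounded operator $N$ are $N_{ij}=D_iND_j$, and we put
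\[|N|_\Pi=\sum_{i,j}\|N_{ij}\|.\]
The operators with $|N|_\Pi<\infty$ form a Banach $*$-algebra, and $\|N\|\leq|N|_\Pi$. We call $N$ \emph{lower triangular} if $N_{ij}=0$ for $i<j$, and use the related terms accordingly. The next lemma is the usual factorization along a chain of projections, see \cite{GK70}.

\begin{lemma}\label{lem:LU}
For every $\varepsilon>0$ there is $\delta>0$, independent of $H$ and $\Pi$, with the following property. If $|W-1|_\Pi<\delta$, then $W=L\Delta R$, where $L^{\pm1}-1$ are strictly lower triangular, $\Delta^{\pm1}$ are block diagonal, and $R^{\pm1}-1$ are strictly upper triangular. Moreover, $|T^{\pm1}-1|_\Pi<\varepsilon$ for $T=L,\Delta,R$.
\end{lemma}

\begin{proof}
Put $N=W-1$. The map $\tau$ which takes the strictly lower triangular part is contractive for $|\cdot|_\Pi$. So the equation $X+\tau(XN)=-\tau(N)$ has a strictly lower triangular solution with $|X|_\Pi\leq|N|_\Pi/(1-|N|_\Pi)$. Then $(1+X)W$ is upper triangular and close to $1$. Let $\Delta$ be its diagonal part, and put $L=(1+X)^{-1}$ and $R=\Delta^{-1}(1+X)W$. The claims about inverses follow from the Neumann series.
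\end{proof}

\section{Almost interlaced flags}\label{sec:flags}

In this section, we show that two flags which are interlaced up to small errors can be made exactly interlaced. For closed subspaces $X,Y$ of $H$, we write $X\subseteq_\eta Y$ if $\dist(x,Y)\leq\eta\|x\|$ for all $x\in X$, that is, if $\|(1-Y)X\|\leq\eta$. Note that $X\subseteq_\eta Y\subseteq_{\eta'}Z$ implies $X\subseteq_{\eta+\eta'}Z$, and that $X\subseteq_\eta Y\subseteq_\eta X$ implies $\|X-Y\|\leq2\eta$.

\subsection{Two lemmas on subspaces}
The first lemma places a subspace between two given ones.

\begin{lemma}\label{lem:sandwich}
Let $X\subseteq Z$ and $X\subseteq_\eta P\subseteq_\eta Z$, with $\eta<1/10$. Then there is a closed subspace $P'$ with $X\subseteq P'\subseteq Z$ and $\|P'-P\|\leq10\eta$.
\end{lemma}

\begin{proof}
Put $D=Z-X$ and $T=X+DPD$. We have $\|P-ZPZ\|\leq2\eta$, and each of $XPX-X$, $XPD$ and $DPX$ has norm at most $\eta$. Hence $\|T-P\|\leq5\eta$, and the spectrum of $T$ lies within $5\eta$ of $\{0,1\}$. Let $P'$ be the spectral projection of $T$ for $(1/2,\infty)$. Then $\|P'-T\|\leq5\eta$. As $T$ is $1$ on $X$ and $0$ on $Z^\perp$, we have $X\subseteq P'\subseteq Z$.
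\end{proof}

If two subspaces almost lie in $P$, their sum need not, since they may meet at a very small angle. The second lemma removes the small angles.

\begin{lemma}\label{lem:join}
Let $0<\delta\leq1/2$, and let $B\subseteq_{\delta^2}P$ and $Q\subseteq_{\delta^2}P$. Then there are a closed subspace $B^+$ and a linear map $u\colon B\to B^+$ such that
\begin{enumerate}
\item $Q\subseteq B^+\subseteq B+Q$ and $B^+\subseteq_{3\delta}P$,
\item $\|ux-x\|\leq\delta\|x\|$ for $x\in B$, and $ux=x$ for $x\in B\cap Q$.
\end{enumerate}
In particular, if $X\subseteq B$ is closed, then $uX$ is closed and $X\subseteq_\delta uX\subseteq_{2\delta}X$.
\end{lemma}

\begin{proof}
Write $B=B_0\oplus B_1$ for the spectral subspaces of the operator $B(1-Q)B$ on $B$ belonging to $[0,\delta^2]$ and $(\delta^2,1]$. Then $B\cap Q\subseteq B_0$. We have $\|(1-Q)x\|\leq\delta\|x\|$ on $B_0$ and $\|(1-Q)x\|\geq\delta\|x\|$ on $B_1$. So $B^+=Q\oplus(1-Q)B_1$ is closed, and $u(x_0+x_1)=Qx_0+x_1$ satisfies (2).

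Let $z=y+(1-Q)x_1\in B^+$, with $y\in Q$ and $x_1\in B_1$. Then $\|y\|\leq\|z\|$ and $\|x_1\|\leq\|z\|/\delta$. Therefore
\[\dist(z,P)\leq\delta^2\bigl(\|y\|+\|x_1\|+\|Qx_1\|\bigr)\leq3\delta\|z\|.\qedhere\]
\end{proof}

\subsection{Exact interlacing}
We call a sequence $(\eta_j)$ of non-negative numbers \emph{negligible} if $\eta_j=O(\lambda^{-j})$ for every $\lambda>1$. Such sequences are stable under sums, constant multiples, shifts and square roots. Each is bounded by a positive decreasing negligible sequence.

The next proof first works at a sparse set of indices and then fills in the gaps. Cutting at sparse indices is familiar from the approximation of quasi-local operators in one dimension, see \cite{RWW22}.

\begin{proposition}\label{prop:flags}
Let $(P_j)$ and $(Q_j)$ be flags, let $m\geq1$, and assume that
\[Q_j\subseteq_{\eta_j}P_j\subseteq_{\eta_j}Q_{j+m}\]
for a negligible sequence $(\eta_j)$. Then there is an increasing sequence of closed subspaces $P'_j$, defined for large $j$, such that $\|P_j'-P_j\|$ is negligible and
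\[Q_j\subseteq P'_j\subseteq Q_{j+2m}.\]
\end{proposition}

\begin{proof}
Let $k$ run through the large multiples of $m$. For subspaces depending on $k$, write $X\preceq Y$ if $X\subseteq_\eta Y$, where $\eta$ is negligible as a function of $k$. For each $k$, we apply the preceding lemmas a number of times which is bounded in terms of $m$. So all errors stay negligible, and the smallness assumptions of the lemmas hold for large $k$.

We first construct closed subspaces $B_k\subseteq B_{k+1}\subseteq\dots\subseteq B_{k+m-1}\subseteq Q_{k+m}$ with
\begin{equation}\label{eq:window}
Q_j\subseteq B_j\preceq P_j\qquad\text{and}\qquad P_k\preceq B_k.
\end{equation}
Lemma \ref{lem:sandwich}, applied to $Q_k\subseteq Q_{k+m}$ and $P_k$, gives $B_k$. Suppose that $B_k\subseteq\dots\subseteq B_l\subseteq Q_{k+m}$ satisfy \eqref{eq:window}, where $l<k+m-1$. Then $B_l\preceq P_{l+1}$ and $Q_{l+1}\preceq P_{l+1}$. Apply Lemma \ref{lem:join} to $B_l$, $Q_{l+1}$ and $P_{l+1}$, with a negligible $\delta$. Put $B_{l+1}=B^+$, and replace $B_j$ by $uB_j$ for $k\leq j\leq l$.

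The new subspaces are nested and lie in $Q_{k+m}$. For $j\leq l$, the map $u$ fixes $Q_j$, because $Q_j$ lies both in the old $B_l$ and in $Q_{l+1}$. So \eqref{eq:window} still holds, and the induction continues.

Now put $P'_k=B_k$ for all large multiples $k$ of $m$. Then $B_{k+m-1}\subseteq Q_{k+m}\subseteq P'_{k+m}$. We define $P'_j$ for $j=k+m-1,\dots,k+1$, in this order. Suppose that $P'_{j+1}$ contains $B_j$ and is negligibly close to $P_{j+1}$. Then $B_j\preceq P_j\preceq P'_{j+1}$. Lemma \ref{lem:sandwich} gives $P'_j$, negligibly close to $P_j$, with $B_j\subseteq P'_j\subseteq P'_{j+1}$. In particular, $P'_j$ contains $B_{j-1}$.

The sequence $(P_j')$ is increasing. For $k\leq j<k+m$ we have
\[Q_j\subseteq B_j\subseteq P'_j\subseteq P'_{k+m}\subseteq Q_{k+2m}\subseteq Q_{j+2m}.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:unitary}
In the situation of Proposition \ref{prop:flags}, let $\varepsilon>0$. There are $j_0\geq1$ and a unitary $W$ such that $|W-1|_P<\varepsilon$ for the flag $P=(P_j)_{j\geq j_0}$, and
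\[Q_j\subseteq W(P_j)\subseteq Q_{j+2m}\qquad\text{for all }j\geq j_0.\]
\end{proposition}

\begin{proof}
Let $(\delta_j)$ be a decreasing negligible bound for $\|P'_j-P_j\|$. For large $j_0$, let $D_j$ and $D'_j$ be the blocks of the flags $(P_j)_{j\geq j_0}$ and $(P_j')_{j\geq j_0}$. Then $\|D_j'-D_j\|\leq2\delta_{j-1}$. Put $W_0=\sum_jD'_jD_j$.

The $(i,j)$ entry of $W_0-1$ is $D_i(D'_j-D_j)D_j$. For $i\neq j$, it also equals $(D_i-D'_i)D'_jD_j$. So its norm is at most $2\delta_{\max(i,j)-1}$, and
\[|W_0-1|_P\leq\sum_{n\geq j_0}4n\,\delta_{n-1}.\]
This tends to $0$ as $j_0\to\infty$. For large $j_0$, the operator $W_0$ is thus invertible, and it maps each $D_j$ onto $D'_j$. As $W_0^*W_0$ is block diagonal, the unitary $W=W_0(W_0^*W_0)^{-1/2}$ also maps $D_j$ onto $D'_j$. The binomial series shows that $|W-1|_P\to0$.
\end{proof}

\section{Comparison of two scales}\label{sec:scales}

We now apply the previous section to spectral flags. The result is one step of the induction in Section \ref{sec:main}. Its first part gives an isomorphism between two spaces of smooth vectors. Its second part adjusts the negative half of the new scale, so that the step can be repeated. It is essential that the exponent $r$ does not depend on $M$.

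\begin{proposition}\label{prop:step}
Let $r\geq1$ and $\rho=2^{14}r$. Let $a,b\geq0$ be self-adjoint on $H$. Assume that, for some constants $C,M$ and all $s\geq1$,
\begin{equation}\label{eq:almost}
\|(1-P^a_s)P^b_{\rho s}\|\leq Ce^{-s/4},\qquad\|(1-P^b_{Ms})P^a_s\|\leq Ce^{-s/4}.
\end{equation}
\begin{enumerate}
\item For every $\varepsilon>0$ there is an invertible operator $U$ on $H$ such that $U(H_a^\infty)=H_b^\infty$, $U^{-1}(H_b^{1/4})\subseteq H_a^r$, and
\[\|(U^{\pm1}-1)x\|_{a,-1/4}\leq\varepsilon\|x\|_{a,-2}\qquad(x\in H).\]
\item There are an equivalent Hilbert norm on $H$ and an operator $c\geq0$, self-adjoint for this norm, such that $H^t_c=H_b^t$ with equivalent norms for all $t\geq0$, and $\|x\|_{c,-1}\leq C\|x\|_{a,-2}$ for $x\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $P_j=P^a_{2^j}$ and $Q_j=P^b_{\rho2^j}$, and choose $m\geq1$ with $\rho2^m\geq M$. By \eqref{eq:almost}, Proposition \ref{prop:unitary} applies. Let $j_0$ and $W$ be as given there, with $|W-1|_P$ as small as we need below.

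Put $\tilde b=W^*bW$ and $\tilde Q_j=P^{\tilde b}_{\rho2^j}$. Then $W$ maps $H^t_{\tilde b}$ isometrically onto $H^t_b$, and
\begin{equation}\label{eq:exact}
\tilde Q_j\subseteq P_j\subseteq\tilde Q_{j+2m}\qquad(j\geq j_0).
\end{equation}
For large $s$, we thus have $P^{\tilde b}_{\rho s}\subseteq P^a_{2s}$ and $P^a_s\subseteq P^{\tilde b}_{\rho2^{2m+1}s}$. Lemma \ref{lem:shift} gives continuous inclusions and an equality:
\begin{equation}\label{eq:incl}
H^t_{\tilde b}\subseteq H_a^{\rho t/4}\quad(t>0),\qquad H^\infty_{\tilde b}=H_a^\infty.
\end{equation}

(1) Consider the coarser flag $\Pi_i=P^a_{s_i}$, where $s_i=8^i2^{j_0}$ and $i\geq0$. We have $|W-1|_\Pi\leq|W-1|_P$. Factor $W=L\Delta R$ along $\Pi$ by Lemma \ref{lem:LU}. Let $N_0$ and $N_1$ be the sums of the entries $L_{i+1,i}$ over even and odd $i$, respectively. Then $N_0^2=N_1^2=0$. So $V=(1+N_0)(1+N_1)$ has the inverse $(1-N_1)(1-N_0)$, and $V$ has the same first subdiagonal as $L$.

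Put $U=LV^{-1}$. The $(i,j)$ entries of $U^{\pm1}-1$ vanish unless $i\geq j+2$, and we may assume that $|U^{\pm1}-1|_\Pi\leq\varepsilon$. On the $j$-th block we have $a\leq s_j$. On the $i$-th block, for $i\geq j+2$, we have $a\geq8s_j$. Hence each entry $N$ of $U^{\pm1}-1$ satisfies
\[\|Nx\|_{a,-1/4}\leq e^{-2s_j}\|N\|e^{2s_j}\|x\|_{a,-2}.\]
Summing over the entries gives the required estimate.

Next, $W=UY$ with $Y=V\Delta R$. Both $Y$ and $Y^{-1}$ map $\Pi_i$ into $\Pi_{i+2}$, and so they map $P^a_s$ into $P^a_{8^3s}$ for large $s$. By Lemma \ref{lem:shift}, they map $H_a^{2^{10}t}$ into $H_a^t$ for all $t>0$. In particular, $Y(H_a^\infty)=H_a^\infty$. By \eqref{eq:incl}, the operator $U=WY^{-1}$ maps $H_a^\infty$ onto $H_b^\infty$, and
\[U^{-1}(H_b^{1/4})=Y(H_{\tilde b}^{1/4})\subseteq Y(H_a^{\rho/16})\subseteq H_a^r.\]

(2) Let $D_j$ and $\tilde D_i$ be the blocks of $P$ and of $\tilde Q=(\tilde Q_i)_{i\geq j_0}$. By \eqref{eq:exact}, $\tilde D_iD_j=0$ unless $j\leq i\leq j+2m$. Thus $|W-1|_{\tilde Q}\leq(2m+1)^2|W-1|_P$, and we may apply Lemma \ref{lem:LU} along $\tilde Q$. We obtain $W=JR'$, where $J^{\pm1}$ are lower triangular, and $R'^{\pm1}-1$ are strictly upper triangular with summable entries.

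A strictly upper triangular entry moves the spectrum of $\tilde b$ downwards. So its norm on $H^t_{\tilde b}$, for $t\geq0$, is at most its norm on $H$. It follows that $R'$ is an automorphism of $H^t_{\tilde b}$, and that $J=WR'^{-1}$ maps $H^t_{\tilde b}$ isomorphically onto $H^t_b$. Give $H$ the norm $\|J^{-1}x\|$ and put $c=J\tilde bJ^{-1}$. Then $\|x\|_{c,t}=\|J^{-1}x\|_{\tilde b,t}$ for all real $t$, which proves the first claim.

The operator $(J^{-1})^*$ is upper triangular, so it maps $P_s^{\tilde b}$ into $P^{\tilde b}_{2s}$ for large $s$. By Lemma \ref{lem:shift} and \eqref{eq:incl}, it maps $H^1_{\tilde b}$ boundedly into $H_{\tilde b}^{1/4}\subseteq H_a^2$. The duality in \eqref{eq:basic} now gives $\|J^{-1}x\|_{\tilde b,-1}\leq C\|x\|_{a,-2}$.
\end{proof}

\section{Spaces with \DN{} and \Om}\label{sec:main}

Throughout this section, $E$ is a Fr\'echet--Hilbert space with \DN{} and \Om. We fix a fundamental sequence $(p_k)_{k\geq0}$ of Hilbertian seminorms. We also fix a dominating Hilbert norm, and write $H_0$ for the corresponding completion of $E$.

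\subsection{Levels}
We first construct enough Hilbert spaces between $E$ and $H_0$ whose elements can be approximated well from $E$.

\begin{definition}
A \emph{level} is a Hilbert space $H$ with continuous inclusions $E\subseteq H\subseteq H_0$ such that $E$ is dense in $H$. A level $F\subseteq H$ is \emph{adapted} to the level $H$ if for every continuous seminorm $p$ on $E$ there is $M$ with the following property: for all $x\in F$ with $\|x\|_F\leq1$ and all $s\geq0$, there is $y\in E$ with
\[\|y\|_F\leq M,\qquad\|x-y\|_H\leq Me^{-s},\qquad p(y)\leq Me^{Ms}.\]
\end{definition}

These notions do not change under equivalent renorming. The norm of a level is dominating on $E$. The next lemma is a standard Mittag-Leffler argument.

\begin{lemma}\label{lem:ML}
For every continuous seminorm $q$ there are a continuous seminorm $q'\geq q$ and constants $M_k\geq1$ with the following property. For $x\in U_{q'}$ and $s\geq0$, there is $y\in E$ with $q(x-y)\leq e^{-s}$ and $p_k(y)\leq M_ke^{M_ks}$ for all $k$.
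\end{lemma}

\begin{proof}
Choose a fundamental sequence $q=q_0\leq q_1\leq\dots$ such that $q_{l+1}$ is associated with $q_l$ in \Om, and put $q'=q_1$. By scaling, there are constants $N_l\geq1$ as follows. If $q_{l+1}(z)\leq A$ and $0<\gamma\leq1\leq A$, there is $z'$ with
\[q_l(z-z')\leq\gamma,\qquad q_{l+2}(z')\leq N_lA(A/\gamma)^{N_l}.\]
Start from $y_0=x$ and use $\gamma=2^{-l-1}e^{-s}$ in the $l$-th step. This gives elements $y_l$ with $q_l(y_l-y_{l+1})\leq2^{-l-1}e^{-s}$ and $q_{l+1}(y_l)\leq C_le^{C_ls}$, where $C_l$ does not depend on $x$ or $s$. The sequence $(y_l)$ converges in $E$. Its limit $y$ satisfies $q(x-y)\leq e^{-s}$ and $q_l(y)\leq C_le^{C_ls}+1$.
\end{proof}

\begin{lemma}\label{lem:level}
Let $H$ be a level, $p$ a continuous seminorm on $E$, and $0<\theta\leq1/4$. There is a self-adjoint $b\geq0$ on $H$ such that $F=H^1_b$ is a level adapted to $H$ and, for $x\in E$,
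\[p(x)\leq C\|x\|_H^{1-\theta}\|x\|_F^\theta,\qquad p(x)\leq C\|x\|_{b,1/2}.\]
\end{lemma}

\begin{proof}
Choose a continuous Hilbert norm $q\geq\|\cdot\|_H$ on $E$ with $p\leq\|\cdot\|_H^{1-\theta}q^\theta$. Let $q'$ and $M_k$ be as in Lemma \ref{lem:ML}. For $j\geq0$, put $w_{k,j}=2^kM_ke^{(2M_k+1)j}$ and
\[|x|_j^2=e^{2j}q(x)^2+\sum_kw_{k,j}^{-2}\,p_k(x)^2.\]
Since $E$ is complete, $E_j=\{x\in E:|x|_j<\infty\}$ is a Hilbert space. On the Hilbert sum $\bigoplus_jE_j$ we have $\sum_jq(x_j)\leq2\|(x_j)\|$. So $(x_j)\mapsto\sum_jx_j$ is a bounded map into $H$. Let $F$ be its image, with the quotient norm.

Let $x\in U_{q'}$, and let $y_j$ be given by Lemma \ref{lem:ML} for $s=2j$. Put $x_0=y_0$ and $x_j=y_j-y_{j-1}$. Then $x=\sum_jx_j$ in $H$ and $|x_j|_j\leq Ce^{-j}$. Thus $E\subseteq F$ continuously. The finite sums $\sum_{j\leq n}x_j$ lie in $E$ and are dense in $F$, so $F$ is a level.

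If $\|x\|_F\leq1$, write $x=\sum_jx_j$ with $\sum_j|x_j|_j^2\leq1$, and put $y=\sum_{j\leq s}x_j$. Then $\|y\|_F\leq1$, $\|x-y\|_H\leq2e^{-s}$ and $p_k(y)\leq\sum_{j\leq s}w_{k,j}$. Hence $F$ is adapted to $H$.

Now let $x\in E$, and choose a representation $x=\sum_jx_j$ of minimal norm. Its partial sums $z_n$ tend to $x$ in $H$ and satisfy $q(z_n)\leq2\|x\|_F$. The inequality $p\leq\|\cdot\|_H^{1-\theta}q^\theta$ shows first that $p(x-z_n)\to0$, and then that $p(x)\leq\|x\|_H^{1-\theta}(2\|x\|_F)^\theta$.

After doubling the norm of $F$, we have $\|\cdot\|_H\leq\|\cdot\|_F$, so $F=H^1_b$ for some $b\geq0$. The seminorm $p$ and the first inequality extend continuously to $F$. Decompose $x\in F$ into its spectral components $v_n$ for $b\in[n,n+1)$. The series converges in $F$, so
\[p(x)\leq C\sum_ne^{n/4}\|v_n\|_H\leq C\|x\|_{b,1/2}.\qedhere\]
\end{proof}

\subsection{The main construction}

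\begin{theorem}\label{thm:main}
There is a self-adjoint operator $a\geq0$ on $H_0$ such that $E=(H_0)^\infty_a$ as Fr\'echet spaces.
\end{theorem}

\begin{proof}
We construct levels $H_n$, self-adjoint operators $a_n\geq0$ on $H_n$, and invertible bounded operators $\Phi_n$ on $H_0$. We write $H_n^t$ for $(H_n)^t_{a_n}$. The following will hold for all $n\geq0$:
\begin{enumerate}[label=(\alph*)]
\item $H^1_n$ is a level adapted to $H_n$, and $p_n\leq C\|\cdot\|_{H_n^{1/2}}$ on $E$;
\item $\|x\|_{H_n^{-1}}\leq C\|x\|_{H_0}$ for $x\in H_n$;
\item $\Phi_n(H_0^\infty)=H_n^\infty$ and $\Phi_n^{-1}(H_n^{1/4})\subseteq H_0^n$;
\item $H_{n+1}=H_n^{1/2}$, with equivalent norms.
\end{enumerate}
Here the constants may depend on $n$. To start, obtain $a_0$ from Lemma \ref{lem:level} with $H=H_0$, $p=p_0$ and $\theta=1/4$, and put $\Phi_0=1$.

\smallskip
\emph{Step 1: the next scale.} Suppose that $H_n$, $a_n$ and $\Phi_n$ satisfy (a)--(c). The space $H=H_n^{1/2}$ is a level. Let $a$ be the operator $a_n$ acting on $H$, so that $H_a^t=H_n^{t+1/2}$.

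By (c) and the closed graph theorem, $\Phi_n^{-1}\colon H_a^\infty\to H_0^\infty$ is continuous. As $H_a^\infty$ is dense in each $H^r_a$, there is $r\geq1$ with
\begin{equation}\label{eq:r}
\Phi_n^{-1}(H_a^r)\subseteq H_0^{n+1}.
\end{equation}
Put $\rho=2^{14}r$. Apply Lemma \ref{lem:level} to $H$, with $p=\|\cdot\|_{a,1/2}+p_{n+1}$ and $\theta=1/(4\rho)$. We obtain an operator $b$ on $H$. Since $E$ is dense in $H^1_b$, we have $H^1_b\subseteq H_a^{1/2}$ and
\[\|x\|_{a,1/2}\leq C\|x\|_H^{1-\theta}\|x\|^\theta_{b,1}\qquad(x\in H^1_b).\]

\smallskip
\emph{Step 2: the flags are almost interlaced.} For $x\in P^b_{\rho s}$, the last inequality gives $\|x\|_{a,1/2}\leq Ce^{s/4}\|x\|_H$. Hence $\|(1-P^a_s)x\|_H\leq Ce^{-s/4}\|x\|_H$, which is the first half of \eqref{eq:almost}.

Next, let $x\in P^a_s$ with $\|x\|_H\leq1$, so that $\|x\|_{a,1/2}\leq e^{s/2}$. By (a), the level $H_a^{1/2}$ is adapted to $H_a^{-1/2}$. We use this for the seminorm $\|\cdot\|_{b,1}$, with $2s$ in place of $s$. We find $y\in E$ with
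\[\|y\|_{a,1/2}\leq Me^{s/2},\qquad\|x-y\|_{a,-1/2}\leq Me^{-3s/2},\qquad\|y\|_{b,1}\leq Me^{s/2+2Ms},\]
where $M$ does not depend on $x$ or $s$. By \eqref{eq:basic}, the first two bounds give $\|x-y\|_H\leq(M+1)e^{-s/2}$. The third gives $\|(1-P^b_{(2M+1)s})y\|_H\leq Me^{-s/2}$. So the second half of \eqref{eq:almost} holds, with $2M+1$ in place of $M$.

\smallskip
\emph{Step 3: the next isomorphism.} Apply Proposition \ref{prop:step}. Let $H_{n+1}$ be $H$ with the norm from part (2), and put $a_{n+1}=c$. Then (d) holds, and (a) holds for $n+1$ by the choice of $b$. By (b),
\[\|x\|_{a,-2}\leq\|x\|_{H_n^{-1}}\leq C\|x\|_{H_0}\qquad(x\in H).\]
Together with part (2), this gives (b) for $n+1$.

Let $U_n$ be the operator from part (1). The same estimate shows that $U_n^{\pm1}-1$ extend to operators $H_0\to H_a^{-1/4}=H_n^{1/4}$ of norm at most $C\varepsilon$. Thus $U_n$ extends to an invertible operator on $H_0$. Put $\Phi_{n+1}=U_n\Phi_n$. Then (c) holds for $n+1$, by part (1) and \eqref{eq:r}.

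By (c) and the closed graph theorem, $\Phi_n^{-1}\colon H_n^{1/4}\to H_0^n$ is bounded. So we may choose $\varepsilon$ so small that, for all $x\in H_0$ and $i\leq n$,
\begin{equation}\label{eq:small}
\|(U_n-1)x\|_{H_i}\leq2^{-n}\|x\|_{H_0},\qquad
\|\Phi_n^{-1}(U_n^{-1}-1)x\|_{H_0^n}\leq2^{-n}\|x\|_{H_0}.
\end{equation}
This completes the induction.

\smallskip
\emph{Step 4: the limit.} By (a) and (d), the norms of the levels $H_n$ form a fundamental system on $E$. As $E$ is complete and dense in each $H_n$, we have $E=\bigcap_nH_n$.

By \eqref{eq:small}, both $\Phi_n$ and $\Phi_n^{-1}$ converge in the operator norm on $H_0$. So $\Phi=\lim\Phi_n$ is invertible, and for each $n$,
\[\Phi=\Phi_n+\sum_{l\geq n}(U_l-1)\Phi_l,\qquad
\Phi^{-1}=\Phi_n^{-1}+\sum_{l\geq n}\Phi_l^{-1}(U_l^{-1}-1).\]
Again by \eqref{eq:small}, the first series maps $H_0$ into $H_n$, and the second maps $H_0$ into $H_0^n$. By (c), we have $\Phi_n(H_0^\infty)\subseteq H_n$ and $\Phi_n^{-1}(E)\subseteq H_0^n$. Hence $\Phi(H_0^\infty)\subseteq H_n$ and $\Phi^{-1}(E)\subseteq H_0^n$ for all $n$. We conclude that $\Phi(H_0^\infty)=E$.

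Finally, the subspaces $X_j=\Phi(P^{a_0}_j)$, for $j\geq0$, form a flag in $H_0$. Let $a$ be the operator which equals $j$ on its $j$-th block. The distances $\dist(x,X_j)$ and $\dist(\Phi^{-1}x,P_j^{a_0})$ agree up to a constant factor. So $(H_0)_a^\infty=\Phi(H_0^\infty)=E$, and the topologies agree by the closed graph theorem.
\end{proof}

Taking $A=e^a$ completes the proof of Theorem \ref{thm:A}.

\subsection{Complemented subspaces}
For Theorem \ref{thm:B}, we also need that a power series space determines its exponents. This is Mityagin's quasi-equivalence theorem \cite{Mit71}. We include a proof in our generality, since it follows quickly from Proposition \ref{prop:unitary}.

\begin{proposition}\label{prop:quasi}
Let $\alpha\colon I\to[0,\infty)$ and $\beta\colon J\to[0,\infty)$. If $\Lambda_\infty(\alpha)\cong\Lambda_\infty(\beta)$, there are a bijection $\sigma\colon J\to I$ and a constant $C$ with
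\[C^{-1}(1+\beta_j)\leq1+\alpha_{\sigma(j)}\leq C(1+\beta_j)\qquad(j\in J).\]
\end{proposition}

\begin{proof}
Identify both spaces with one space $S$. Let $H$ be its completion for a continuous Hilbert norm which is larger than both $\ell_2$-norms. The subspaces $X_n$ of vectors supported in $\{i:\alpha_i\leq n\}$ form a flag in $H$. Let $a$ equal $n$ on its $n$-th block. The dimension of this block is the number of $i$ with $\lceil\alpha_i\rceil=n$.

The $k$-th norm of $\Lambda_\infty(\alpha)$ is at most $e^{kn}\|\cdot\|_H$ on $X_n$, so $H_a^\infty\subseteq S$. Truncating vectors of $S$ gives the reverse inclusion. Define $b$ from $\beta$ in the same way. Then $H_a^\infty=S=H_b^\infty$, so for some $K\geq1$ we have $\|\cdot\|_{a,1}\leq C\|\cdot\|_{b,K}$ and $\|\cdot\|_{b,1}\leq C\|\cdot\|_{a,K}$ on $S$.

Hence Proposition \ref{prop:unitary} applies to $P_j=P^a_{2^j}$ and $Q_j=P^b_{2^j/(2K)}$, with $2^m\geq4K^2$. Put $k_l=j_0+2ml$, and choose an orthonormal basis of $H$ compatible with the chain
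\[Q_{k_0}\subseteq W(P_{k_0})\subseteq Q_{k_1}\subseteq W(P_{k_1})\subseteq\cdots.\]
By counting dimensions, we can index this basis by $I$ so that the vectors in the $l$-th block of $(W(P_{k_l}))_l$ have $1+\alpha_i$ comparable to $4^{ml}$. We can index it by $J$ in the same way, using $(Q_{k_l})_l$. The two block numbers of a basis vector differ by at most one, so the two indexings give $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\Lambda_\infty(\alpha)=S_1\oplus S_2$. By Theorem \ref{thm:A}, $S_i\cong\Lambda_\infty(\beta_i)$ for some $\beta_i\colon J_i\to[0,\infty)$. Apply Proposition \ref{prop:quasi} to $\alpha$ and the disjoint union of $\beta_1$ and $\beta_2$. We obtain $S_1\cong\Lambda_\infty(\alpha|_{\sigma(J_1)})$.

The space $\Lambda_\infty(\alpha)$ is reflexive. So each continuous projection on its strong dual is the transpose of a projection on $\Lambda_\infty(\alpha)$, and the second statement follows from the first.
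\end{proof}

\section{The heart of the Fr\'echet--Hilbert spaces}\label{sec:heart}

Let $\FH$ be the category of separable Fr\'echet--Hilbert spaces. Among the Fr\'echet spaces, it is closed under finite products, closed subspaces and Hausdorff quotients. So it is quasi-abelian, and its conflations are the algebraically exact sequences. By \cite{Sch99} or \cite[Theorem 1.3]{HKRW23}, the embedding into the left heart induces an equivalence $\Db(\FH)\simeq\Db(\mathcal{LH}(\FH))$. We write $\Ext^n(E,F)=\Hom_{\Db(\FH)}(E,\Sigma^nF)$.

Let $\PS\subseteq\FH$ be the full subcategory of spaces isomorphic to a power series space of infinite type. We use the following splitting theorem of Vogt.

\begin{theorem}[{\cite[Theorem 30.1]{MV97}}]\label{thm:split}
An exact sequence $0\to F\to X\to E\to0$ of Fr\'echet--Hilbert spaces splits if $E$ has \DN{} and $F$ has \Om.
\end{theorem}

Let $\Lambda\in\PS$ be the space of entire functions with Taylor coefficients in $\ell_2$, and put $\Pi=\ell_2^{\mathbb Z}$. Multiplication by $\sin\pi z$ and evaluation at the integers give a conflation
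\begin{equation}\label{eq:borel}
\Lambda\rightarrowtail\Lambda\overset{v}{\twoheadrightarrow}\Pi.
\end{equation}
The map $v$ is onto by the usual interpolation series with convergence factors. Every $E\in\FH$ has a canonical resolution by the product of its local Hilbert spaces, see \cite[\S26]{MV97}. After adding the identity of $\Pi$, it takes the form
\begin{equation}\label{eq:canonical}
E\rightarrowtail\Pi\overset{d}{\twoheadrightarrow}\Pi.
\end{equation}
An operator from a closed subspace of a Fr\'echet--Hilbert space to a Hilbert space extends, by orthogonal projection in a local Hilbert space. So $\Pi$ is injective in $\FH$, and $\Ext^n$ vanishes on $\FH$ for $n\geq2$.

The following proof combines Theorem \ref{thm:A} with the classical arguments of Vogt and Wagner \cite{Vog77,VW80}. The new point is that the Ext-orthogonal spaces are power series spaces, and not merely their summands.

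\begin{theorem}\label{thm:heart}
\begin{enumerate}
\item A space $E\in\FH$ lies in $\PS$ if and only if $\Ext^1(E,\Lambda)=0$ and $\Ext^1(\Lambda,E)=0$. In particular, $\PS$ is idempotent complete.
\item The inclusion of $\PS$ induces a triangle equivalence $\Kb(\PS)\simeq\Db(\mathcal{LH}(\FH))$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Theorem \ref{thm:split} shows that the conditions are necessary. Conversely, assume that both groups vanish. As $\Ext^1(E,\Lambda)=0$, the embedding $E\to\Pi$ lifts through $v$ to an embedding $E\to\Lambda$. So $E$ has \DN.

Let $X$ be the pullback of $d$ along $v$. It is an extension of $\Lambda$ by $E$, so $X\cong E\oplus\Lambda$. The pullback $X'$ of $v$ along $dv$ maps onto $X$, by $(f',f)\mapsto(vf',f)$, where $dvf'=vf$. It is an extension of $\Lambda$ by $\Lambda$, so $X'\cong\Lambda\oplus\Lambda$ by Theorem \ref{thm:split}. Hence $E$ is a quotient of $\Lambda\oplus\Lambda$ and has \Om. Theorem \ref{thm:A} now gives $E\in\PS$.

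(2) For $S,S'\in\PS$, we have $\Ext^n(S,S')=0$ for all $n\neq0$. By induction on the lengths of complexes, $\Kb(\PS)\to\Db(\FH)$ is fully faithful. Its essential image is a triangulated subcategory. It contains $\Pi$ by \eqref{eq:borel}, and hence every object of $\FH$ by \eqref{eq:canonical}. These objects generate $\Db(\FH)$.
\end{proof}

\begin{remark}
The construction in Section \ref{sec:main} takes place in the completion for a single dominating norm. It therefore does not apply to spaces without a continuous norm, and we do not determine the complemented subspaces of $s^{\mathbb N}$ or of the PLS-space of distributions.
\end{remark}

\end{document}
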